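\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Open}{\mathrm{Open}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\var}{var}

\begin{document}

\title{Subcritical surgery can create Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every odd dimension at least $13$ we construct a contact manifold
that has no symplectically aspherical filling, but becomes
subcritically Stein fillable after subcritical contact surgeries.
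Every $k\geq 2$ occurs as the index of a single surgery with this effect.
Eliashberg's theorem on fillings of $3$-dimensional connected sums
therefore does not extend to subcritical surgery in higher dimensions.
We also exhibit belt spheres that are homotopically essential in every
aspherical filling. The examples are open books whose monodromy is
built from the fibred Dehn twist on a hyperplane complement in a
Grassmannian. The obstruction to filling them comes from the homological
uniqueness theorem for fillings of subcritical contact manifolds.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the question whether a subcritical contact surgery
can be undone on the level of symplectic fillings. All fillings
are understood to be strong ones. A filling $(W,\omega)$ is
\emph{symplectically aspherical} if $[\omega]$ vanishes on $\pi_2(W)$;
Stein fillings and Liouville fillings are examples.

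A contact surgery of \emph{index} $k$ on a contact manifold $(M,\xi)$ of
dimension $2n-1$ is performed along an isotropic $(k-1)$-sphere, and it
is \emph{subcritical} if $k<n$. By Weinstein's construction~\cite{wein91},
a filling of $(M,\xi)$ gives rise to a filling of the surgered manifold:
one attaches a handle of index~$k$. For critical surgeries
there is no converse, since they can turn an overtwisted manifold into a
Stein fillable one~\cite{cmp19}. For subcritical surgeries in dimension
three, however, the converse is a basic structure theorem,
see \cite{elia90} and \cite[Chapter~16]{ciel12}.

\begin{thm}[Eliashberg]
\label{thm:Eliashberg}
Let $(M',\xi')$ be obtained from a closed, possibly disconnected contact
$3$-manifold $(M,\xi)$ by a surgery of index~$1$. Then, up to deformation,
every filling of $(M',\xi')$ is obtained from a filling of $(M,\xi)$
by attaching a Weinstein $1$-handle.
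\end{thm}

There has been evidence both for and against an analogue in higher
dimensions. Bowden, Crowley and Stipsicz~\cite{bcs15} found Stein
fillable contact structures on connected sums whose summands carry no such
structure. Ghiggini, Niederkr\"uger and Wendl~\cite{gnw16} then showed
that these structures are not contact connected sums. They also
proved that the belt sphere of a subcritical surgery is null-bordant in
every symplectically aspherical filling, and null-homotopic if the contact
manifold has dimension five. Barth, Geiges and Zehmisch~\cite{bgz19}
showed that a simply connected contact manifold of dimension at least five
with a subcritical Stein filling has only one aspherical filling up to
diffeomorphism, as an analogue of Theorem~\ref{thm:Eliashberg}
would lead one to expect; see Zhou~\cite{zhou23} for extensions. To our
knowledge it has remained open whether a subcritical contact surgery can
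create fillability.

We show that it can, and that the surgered manifold may even belong to
the class studied in~\cite{bgz19}.

\begin{thm}
\label{thm:main}
For every $n\geq 7$ there are closed, connected contact manifolds
$(M,\xi)$ and $(M',\xi')$ of dimension $2n-1$ with the following properties:
\begin{itemize}
\item[(a)] $(M,\xi)$ has no symplectically aspherical filling. In
particular, it is neither Stein nor Liouville fillable.
\item[(b)] $(M',\xi')$ has a subcritical Stein filling.
\item[(c)] $(M',\xi')$ is obtained from $(M,\xi)$ by finitely many
subcritical contact surgeries.
\end{itemize}
If $n\equiv 3\bmod 4$, then for any given $k\in\{2,\ldots,n-2\}$ the
manifolds can be chosen such that (c) holds with a single surgery,
of index~$k$.
\end{thm}

The proof is given in Section~\ref{section:proof}. By considering the
first fillable manifold in the sequence of surgeries, we obtain the
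following consequence.

\begin{cor}
In each odd dimension at least $13$, and for each of the three notions
of Stein, Liouville and symplectically aspherical fillability, there is a
non-fillable contact manifold that becomes fillable after one
subcritical surgery.
\end{cor}

The same examples show that `null-bordant' cannot be improved to
`null-homotopic' in the theorem of Ghiggini--Niederkr\"uger--Wendl.
This is proved in Section~\ref{section:belt}.

\begin{thm}
\label{thm:belt}
For $n\geq 7$, $n\equiv 3\bmod 4$ and $k=n-2$, the surgery in
Theorem~\ref{thm:main} can be chosen such that its belt sphere is
homotopically essential in every symplectically aspherical filling
of $(M',\xi')$.
\end{thm}

The idea is as follows. The complement of a generic hyperplane section in
the Grassmannian of $2$-planes in $\C^{2r+1}$ is a subcritical Stein
manifold; this is an instance of results of Biran--Cieliebak~\cite{bici01}
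and Biran--Jerby~\cite{bije13}. It carries a fibred Dehn twist~$\tau$,
for which see~\cite{cdvk14}. In Section~\ref{section:twist} we show
that $\tau$ is detected by a homotopy group. Because the manifold is
subcritical, $\tau$ can be supported near a subcritical isotropic
submanifold. The $h$-principle then allows us to transplant $\tau$ into
other Weinstein domains and to move it around, see
Section~\ref{section:transplant}. We let the monodromy of an open book be
the quotient of two such twists, placed so that they cancel once a further
handle has been attached to the page. If the open book had an aspherical
filling, the theorem of Barth--Geiges--Zehmisch, applied after the
surgery, would force this filling to be homotopy equivalent to the page.
This is explained in Section~\ref{section:open}, and it is incompatible
with the homotopical properties of~$\tau$.

\begin{rem}
Three cases are not settled here: surgeries of index~$1$, which include
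connected sums; the dimensions $5$ to $11$; and fillings that are not
aspherical. In particular, we do not claim that $(M,\xi)$ has no strong
filling at all.
\end{rem}

\section{Fillings of open books}
\label{section:open}

\subsection{Open books and surgery}
Let $(A,\rmd\lambda)$ be a connected Weinstein domain of dimension
$2n-2\geq 4$. Write $\Symp^c(A)$ for the group of symplectomorphisms
supported in the interior. We have
$H^1(A,\partial A;\R)\cong H_{2n-3}(A;\R)=0$, so for $\phi\in\Symp^c(A)$
the form $\phi^*\lambda-\lambda$ has a unique compactly supported primitive.
Giroux's construction \cite[Section~7.3]{geig08} yields a contact manifold
$\Open(A,\phi)$ with page $A$ and monodromy~$\phi$. We regard $A$ as a
subset of $\Open(A,\phi)$ by choosing a page. Since the Liouville flow can
be used to shrink supports, the choice of a Liouville domain with a given
completion is immaterial. We use the following standard facts,
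see \cite[Section~4]{bgz19} and \cite[Section~4]{koer17}.

\begin{itemize}
\item[(O1)] Isotopic elements of $\Symp^c(A)$ give contactomorphic open
books. The contactomorphism, which comes from Gray stability, respects
the inclusion of the page up to homotopy.
\item[(O2)] $\Open(A,\id)$ is the boundary of the subcritical Stein domain
$A\times D^2$, with corners rounded.
\item[(O3)] Let $A'$ be obtained from $A$ by attaching a Weinstein handle of
index~$k$, and extend $\phi$ by the identity. Then $\Open(A',\phi)$ is
obtained from $\Open(A,\phi)$ by a contact surgery of index $k$ along the
attaching sphere, which lies in the binding. The $2n$-dimensional handle of
this surgery is the product of the handle of the page with~$D^2$.
\end{itemize}

The surgery in (O3) is subcritical, since $k\leq n-1$. If $W$ is a filling
of $\Open(A,\phi)$, the filling $W'$ of $\Open(A',\phi)$ obtained by
attaching the handle is homotopy equivalent to $W\cup_A A'$, compatibly
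with the inclusions of $W$ and~$A'$.

\subsection{The homotopy type of a filling}
Holomorphic curves enter this paper only through the following
result, which is \cite[Theorem~1.2]{bgz19}.

\begin{thm}[Barth--Geiges--Zehmisch]
\label{thm:BGZ}
Suppose the closed, connected contact manifold $(M,\xi)$ of dimension
$2n-1\geq 3$ has a subcritical Stein filling homotopy equivalent to a complex
of dimension $\ell\leq n-1$. Let $W$ be a symplectically aspherical filling of
$(M,\xi)$. Then $H_j(M)\rightarrow H_j(W)$ is an isomorphism for
$j\leq\ell$, and $H_j(W)=0$ for $j>\ell$. If $\pi_1(M)$ is abelian,
then $\pi_1(M)\rightarrow\pi_1(W)$ is an isomorphism.
\end{thm}

\begin{prop}
\label{prop:page}
Suppose that $\pi_1(A)$ is free abelian. Let $A'$ be obtained from $A$ by
attaching Weinstein handles of index at least~$3$ (possibly none), and let
$\phi\in\Symp^c(A)$ be isotopic to the identity in $\Symp^c(A')$.
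Then for every symplectically aspherical filling $W$ of $\Open(A,\phi)$
the inclusion $A\rightarrow W$ is a homotopy equivalence.
\end{prop}

\begin{proof}
Attach the handles from (O3) to~$W$. This gives a filling $W'$ of
$\Open(A',\phi)\cong\partial(A'\times D^2)$. It is symplectically
aspherical, because $\pi_2(W)\rightarrow\pi_2(W')$ is surjective.
The fundamental group of $\partial(A'\times D^2)$ is
$\pi_1(A')=\pi_1(A)\cong\Z^\rho$, so $A'\rightarrow W'$ is an isomorphism on
$\pi_1$ by Theorem~\ref{thm:BGZ}.

Write $A'_\nu\subset W'_\nu$ for the finite covers belonging to the subgroup
$\nu\Z^\rho$. Both $W'_\nu$ and $A'_\nu\times D^2$ are aspherical fillings
of $\partial(A'_\nu\times D^2)$. Applying Theorem~\ref{thm:BGZ} to both, we
see that $H_*(W'_\nu,A'_\nu)=0$ for all $\nu\geq 1$.

We claim that the relative homology $H_*(\widetilde{W}',\widetilde{A}')$
of the universal covers vanishes as well. Otherwise, let $N$ be the
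non-zero group of lowest degree~$j$. It is a finitely generated module over
the Noetherian ring $\Lambda=\Z[t_1^{\pm1},\ldots,t_\rho^{\pm1}]$, so
$N/\mathfrak{m}N\neq 0$ for some maximal ideal~$\mathfrak{m}$. The field
$\Lambda/\mathfrak{m}$ is finite, so $\mathfrak{m}$ contains all
$t_i^\nu-1$ for a suitable~$\nu$. Then
\[ H_j(W'_\nu,A'_\nu)\cong N/(t_1^\nu-1,\ldots,t_\rho^\nu-1)N\neq 0,\]
a contradiction.

The handles do not affect fundamental groups, so $A\rightarrow W$ is an
isomorphism on~$\pi_1$. From $W'\simeq W\cup_A A'$ and excision we obtain
$H_*(\widetilde{W},\widetilde{A})\cong
H_*(\widetilde{W}',\widetilde{A}')=0$. Whitehead's theorem finishes the proof.
\end{proof}

\subsection{Variation}
Let $D\subset A$ be a properly embedded disc and $\phi$ a diffeomorphism
of $A$ with support in the interior. The discs $D$ and $\phi(D)$ agree near
the boundary. Together they define a map
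\[ \var(\phi,D)\co S^{\dim D}\longrightarrow A,\]
the \emph{variation} of $\phi$ on~$D$. Its homotopy class depends only on
the smooth isotopy class of~$\phi$; we ignore its orientation. The
variation is null-homotopic in the open book with monodromy~$\phi$,
where it bounds the ball $(D\times[0,1])\cup(\partial D\times D^2)$ swept out
by $D$ as the page makes a full turn. With Proposition~\ref{prop:page} this
gives our obstruction to fillability.

\begin{cor}
\label{cor:obstruction}
Let $A$ and $\phi$ be as in Proposition~\ref{prop:page}. If $\var(\phi,D)$
is essential in $A$ for some disc~$D$, then $\Open(A,\phi)$ has no
symplectically aspherical filling.
\qed
\end{cor}

\section{A twist on a subcritical manifold}
\label{section:twist}
Throughout the remainder of the paper we fix an integer $r\geq 2$ and set
\[ d:=4r-4,\qquad m:=4r=d+4.\]

\subsection{A hyperplane complement}
Let $X$ be the Grassmannian of complex $2$-planes in $\C^{2r+1}$; its real
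dimension is $d+m$. Write $e_1,\ldots,e_{2r+1}$ for the standard basis.
Define an antilinear map $J$ by
\[ Je_{2i-1}=e_{2i},\quad Je_{2i}=-e_{2i-1}\quad (1\leq i\leq r),
\qquad Je_{2r+1}=0,\]
and consider the skew-symmetric form
\[ \Omega(v,w):=\langle w,Jv\rangle=
\sum_{i=1}^r(v_{2i-1}w_{2i}-v_{2i}w_{2i-1}).\]
This form is a section of the Pl\"ucker line bundle. Its zero set is the
hyperplane section $H:=\{P\in X\co\Omega|_P=0\}$. On $X\setminus H$ we have
the exhausting function
\[ \psi(P):=-\log|\Omega(v,w)|^2,\qquad
\text{$(v,w)$ a unitary basis of $P$}.\]
It is a K\"ahler potential for the Fubini--Study form~$\omega$.
Let $K\subset X$ be the set of $J$-invariant planes in
$\C^{2r}=\mathbb{H}^r$. Thus $K=\HP^{r-1}$ has dimension~$d$.

\begin{lem}
The hypersurface $H$ is cut out transversely. The critical set of $\psi$
is~$K$, and this is a Morse--Bott minimum.
\end{lem}

\begin{proof}
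Vary a unitary basis $(v,w)$ of $P$ by adding small vectors from~$P^\perp$.
The norm of $v\wedge w$ is constant to first order. The derivative of
$\Omega(v,w)$ is complex linear in these vectors, and it vanishes if and only
if $\Omega(P,P^\perp)=0$, that is, if $JP\subset P$. For $P\in H$ this would
put $P$ into the $1$-dimensional kernel of~$\Omega$, which is impossible.
For $P\notin H$ the map $J$ is injective on~$P$, so the condition says that
$P=JP\in K$.

The group $\mathrm{Sp}(r)$ preserves $\psi$ and acts transitively on~$K$, so
it suffices to compute the Hessian at the span of $e_1,e_2$. For the plane
spanned by $e_1+\alpha$ and $e_2+\beta$ with $\alpha,\beta\perp e_1,e_2$,
the quadratic part of $\psi$ is
\[ |\alpha|^2+|\beta|^2-2\,\mathrm{Re}\,\Omega(\alpha,\beta)
=|\beta-J\alpha|^2+|\alpha_{2r+1}|^2.\]
This form is non-negative, and its null space has real dimension $4r-4$.
\end{proof}

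Let $U$ be a large sublevel set of~$\psi$. By the lemma, $U$ is the total
space of a $D^m$-bundle $\pi\co U\rightarrow K$. The Liouville form
defined by $\psi$ vanishes along~$K$, so $K$ is isotropic, and the
backward Liouville flow contracts $U$ onto~$K$. After a small perturbation
of the Morse--Bott structure, $U$ is a Weinstein domain with handles of index
$0,4,\ldots,d$. Notice that $\dim U=2d+4$, so $K$ is subcritical.

\subsection{The twist}
A closed tubular neighbourhood of $H$ in $(X,\omega)$ carries a Hamiltonian
circle action of period $1$ that rotates the normal discs. Let $\mu$
be its moment map. Choose a function of $\mu$ that agrees with $\mu$ near $H$
and is constant near the boundary of the neighbourhood. The time-$1$
map of its Hamiltonian flow is the identity near~$H$, and outside the
neighbourhood. For $U$ large enough it defines an element
\[ \tau\in\Symp^c(U),\]
the \emph{fibred Dehn twist}. We may assume that $\tau$ is the identity
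near~$K$.

Let $L:=\{v\wedge w\co\text{$(v,w)$ a unitary $2$-frame in $\C^{2r+1}$}\}$.
This is a principal circle bundle over~$X$. The argument of the function
$\Omega\co L\rightarrow\C$ defines an open book on $L$ with binding $L|_H$, whose
open page $\{\Omega>0\}$ projects diffeomorphically onto $X\setminus H$.
The circle action permutes the pages and returns to the identity after a
full turn, but it rotates the binding. Correcting for this rotation, we see
that $L$ is the smooth open book with page $U$ and monodromy
$\tau^{\pm1}$; compare~\cite{cdvk14}. The sign will not matter.

\subsection{The variation of the twist}
Let
\[ \theta\in\pi_m(U)=\pi_m(K)\]
be the variation of $\tau$ on a fibre of~$\pi$. Write
$h\co S^{m-1}\rightarrow K$ for the quaternionic Hopf map, and
$\eta$ for the generator of $\pi_m(S^{m-1})=\Z_2$.

\begin{prop}
\label{prop:theta}
The class $h\circ\eta$ is an integer multiple of~$\theta$.
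\end{prop}

\begin{proof}
The open book $L$ is the union of two thickened pages. Turning the
handle decomposition of one of them upside down, we see that $L$ is obtained
from $U$, up to homotopy, by attaching one cell in each of the dimensions
$m+1,m+5,\ldots,m+d+1$. The cocore of the $d$-handle of $U$ is a fibre
of~$\pi$, so the $(m+1)$-cell is attached along~$\pm\theta$. Since $U$ is
simply connected, $\theta$ generates the kernel of
$\pi_m(U)\rightarrow\pi_m(L)$.

It remains to show that $h\circ\eta$ is null-homotopic in~$L$. Let $Q$ be
the Stiefel manifold of unitary $2$-frames in~$\C^{2r+1}$. The composite
of $h$ with the inclusion $K\subset U\subset L$ is $v\mapsto v\wedge Jv$,
so it factors through~$Q$. The bundle
$S^{m-1}\rightarrow Q\rightarrow S^{m+1}$ has no section, because $2r+1$
is odd~\cite[\S24]{stee51}. Hence the first map in the exact sequence
\[ \pi_{m+1}(S^{m+1})\longrightarrow\pi_m(S^{m-1})=\Z_2\longrightarrow
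\pi_m(Q)\longrightarrow 0\]
is surjective, and $\pi_m(Q)=0$.
\end{proof}

\begin{lem}
\label{lem:Whitehead}
We have $\theta\neq 0$. For $j\geq 2$, the Whitehead product $[\iota_j,\theta]$
with the generator $\iota_j$ of $\pi_j(S^j)$ is non-zero in
$\pi_{j+m-1}(S^j\vee K)$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:theta} it is enough to prove this with
$\theta_0:=h\circ\eta$ in place of~$\theta$. In this proof $\Omega$ denotes
the loop space, and $\flat$ the adjoint of a map. The fibre $S^3$ of $h$ is
null-homotopic in $S^{m-1}$, so $\Omega K\simeq\Omega S^{m-1}\times S^3$, and
$\Omega h$ has a left homotopy inverse. In particular, $\theta_0\neq 0$.

The homotopy fibre of $S^j\vee K\rightarrow S^j\times K$ is the suspension
of $\Omega S^j\wedge\Omega K$. Its inclusion is injective on homotopy groups,
and it is the universal Whitehead product~\cite{gane65}. Thus
$[\iota_j,\theta_0]$ is the image of the suspension of
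$\iota_j^\flat\wedge\theta_0^\flat$. Now
$\theta_0^\flat=\Omega h\circ\iota_{m-1}^\flat\circ\eta$, and each map
$\iota_i^\flat\co S^{i-1}\rightarrow\Omega S^i$ has a left inverse after one
suspension. Composing $\iota_j^\flat\wedge\theta_0^\flat$ with these left
inverses gives the stable class of~$\eta$, which is non-zero.
\end{proof}

Conjugation with the Liouville flow gives an isotopy of $\tau$ in
$\Symp^c(U)$ that shrinks its support into any given neighbourhood of~$K$.
This does not change~$\theta$. From now on we take the support of $\tau$ to
be as close to $K$ as required.

\section{Transplanting the twist}
\label{section:transplant}

\subsection{The pages}
\label{subsection:pages}
Fix a closed $d$-disc $\Delta\subset K$, and identify $\pi^{-1}(\Delta)$
with $D^m\times\Delta$. Choose integers $a,b$ with
\[ 0\leq a\leq d-1,\qquad 2\leq b\leq d.\]
Attach to $U$ two cancelling pairs of Weinstein handles, of indices
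$(a+1,a+2)$ and $(b,b+1)$, along disjoint balls in
$\partial D^m\times\Delta$; see \cite[Chapter~12]{ciel12}. Call the result
$\overline{V}$. Let $V\subset\overline{V}$ be the Weinstein domain that
contains only the lower handle of each pair. Then
\[ V\simeq K\vee S^{a+1}\vee S^b.\]
We write $s$ and $t$ for the inclusions of $S^{a+1}$ and $S^b$,
respectively. Let $V_s$ and $V_t$ be the Weinstein domains obtained from
$V$ by attaching the handle that cancels $s$ or~$t$, respectively.

Smoothly, each of the four handles is the product of $\Delta$ with an
$m$-dimensional handle attached to~$D^m$. So we can write
\[ V=U\cup(Y\times\Delta),\quad V_s=U\cup(Y_s\times\Delta),\quad
V_t=U\cup(Y_t\times\Delta),\quad
\overline{V}=U\cup(\overline{Y}\times\Delta),\]
where $D^m\subset Y\subset Y_s,Y_t\subset\overline{Y}$. Here
$Y\simeq S^{a+1}\vee S^b$, and $\overline{Y}$ is a ball. The centre
$0\in D^m$ serves as base point. We also allow the first pair of handles to
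be omitted, in which case $Y\simeq S^b$.

\subsection{Families of embeddings}
Let $c\geq 0$ be an integer. Consider a smooth map
\[ g\co\Delta\times\R^c\longrightarrow\Int Y\]
that equals $0$ outside a compact subset of
$\Int\Delta\times\{|p|<1\}$. We call such maps \emph{compactly supported},
and homotopies between them are understood to be of the same kind. For
$p\in\R^c$ define a smooth embedding $f_p\co K\rightarrow V$ by
\[ f_p(u):=\begin{cases}
\bigl(g(u,p),u\bigr)\in Y\times\Delta & \text{for $u\in\Delta$},\\
u                                     & \text{otherwise}.
\end{cases}\]
For $|p|\geq 1$ this is the inclusion. All homotopies of families below are
fixed for $|p|\geq 1$. If $c=0$, a family is a single embedding, and
conditions on $|p|\geq 1$ are void.

\begin{lem}
\label{lem:h-principle}
There is a smooth family $(e_p)_{p\in\R^c}$ of symplectic embeddings of a
neighbourhood of $K\subset U$ into $\Int V$, equal to the inclusion for
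$|p|\geq 1$, with the following properties:
\begin{itemize}
\item[(i)] The family $(e_p|_K)$ is homotopic to $(f_p)$ through families of
smooth embeddings into~$V$.
\item[(ii)] If $g$ is null-homotopic in $Y_t$, then the restriction of
$(e_p)$ to a smaller neighbourhood of $K$ is homotopic to the constant family
of inclusions, through families of symplectic embeddings into~$V_t$.
The same holds with $s$ in place of~$t$.
\end{itemize}
\end{lem}

\begin{proof}
A \emph{formal embedding} of $K$ into an exact symplectic manifold $V'$ of
dimension $2d+4$ consists of a smooth embedding $f\co K\rightarrow V'$, an
isomorphism $TU|_K\rightarrow f^*TV'$ of symplectic vector bundles, and a
homotopy of bundle monomorphisms from $Tf$ to the restriction of this
isomorphism to~$TK$. We call it \emph{genuine} if the homotopy is constant;
then $f$ is isotropic.

Gromov's $h$-principle for subcritical isotropic embeddings holds in
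parametric and relative form, see \cite[Section~12.4]{elmi02}.
Restriction to $TK$ is a fibration from symplectic bundle
isomorphisms to isotropic monomorphisms. It follows that the inclusion of the
genuine embeddings into the formal ones is a weak homotopy equivalence. By
the isotropic neighbourhood theorem \cite[Lecture~5]{wein77}, a compact
family of genuine embeddings extends to a family of symplectic embeddings of
a neighbourhood of $K\subset U$, with the prescribed differential along~$K$.
This extension can be carried out relative to a subfamily on which it is
already given.

Identify $\overline{Y}$ with a round ball centred at~$0$. For every
compactly supported map $\gamma\co\Delta\rightarrow\Int\overline{Y}$,
scaling defines an isotopy from the inclusion $K\subset\overline{V}$
to the graph of~$\gamma$. Parallel transport along this isotopy, with
respect to a fixed symplectic connection, turns the graph
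into a formal embedding. This formal embedding depends continuously
on~$\gamma$. For $\gamma=0$ it is the genuine inclusion. If
$\gamma$ has values in $Y$, $Y_s$ or~$Y_t$, it is a formal embedding
into $V$, $V_s$ or $V_t$, respectively.

In this way $(f_p)$ becomes a family of formal embeddings into~$V$.
Deform it into a genuine family, and extend this to a neighbourhood of~$K$.
This defines $(e_p)$, and (i) holds. A null-homotopy of $g$ in $Y_t$ gives a
homotopy of formal families in $V_t$ from $(f_p)$, and hence from the genuine
family, to the constant one. The relative $h$-principle and the
neighbourhood theorem then give (ii). The argument for $V_s$ is the same.
\end{proof}

\subsection{The monodromy}
\label{subsection:monodromy}
Let $\tau$ be supported so close to $K$ that all the embeddings in
Lemma~\ref{lem:h-principle} are defined on its support. Set
\[ \tau_p:=e_p\circ\tau\circ e_p^{-1},\qquad
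\phi_p:=\tau_p\circ\tau^{-1}\in\Symp^c(V),\]
where all maps are extended by the identity. Then $\phi_p=\id$ for
$|p|\geq 1$.

We turn this family into a single symplectomorphism by suspension. For the
use of such constructions in the study of symplectic mapping classes,
compare~\cite{cks18}. Let $\lambda$ be the Liouville form of~$V$, and set
$\Phi(x,p):=\phi_p(x)$. Since each $\phi_p$ is exact, there are compactly
supported functions $G_0,G_1,\ldots,G_c$ on $\Int V\times\R^c$ with
\[ \Phi^*\lambda=\lambda+\rmd G_0+\sum_{i=1}^cG_i\,\rmd p_i.\]
Put $G:=(G_1,\ldots,G_c)$. Give $T^*T^c=T^c\times\R^c$ the coordinates $(q,p)$
and the Liouville form $p\,\rmd q$. Let
\[ A:=V\times T^c\times\{|p|\leq 2\},\]
with corners rounded, and define
\[ \Psi\co A\longrightarrow A,\qquad
\Psi(x,q,p):=\bigl(\phi_p(x),\,q+G(x,p),\,p\bigr).\]
Then
\[ \Psi^*(\lambda+p\,\rmd q)=\lambda+p\,\rmd q+\rmd(G_0+p\cdot G),\]
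so $\Psi\in\Symp^c(A)$. For $c=0$ we simply have $A=V$, and $\Psi$ is the
quotient of a transplanted copy of $\tau$ and $\tau$ itself.

Define $A_s$ and $A_t$ in the same way as~$A$, starting from $V_s$
and~$V_t$. All these are Weinstein domains, after perturbing the Morse--Bott
structure of $T^*T^c$ by a small Morse function on~$T^c$. Up to deformation,
$A_t$ is obtained from $A$ by attaching Weinstein handles of indices
$b+1,\ldots,b+1+c$, one for each critical point of that function.

\begin{prop}
\label{prop:trivial}
If $g$ is null-homotopic in $Y_t$, then $\Psi$ is isotopic to the identity
in $\Symp^c(A_t)$. The same holds with $s$ in place of~$t$.
\end{prop}

\begin{proof}
Conjugate $\tau$ by the embeddings in Lemma~\ref{lem:h-principle}~(ii).
This deforms $(\phi_p)$ into the constant family $\id$ through families in
$\Symp^c(V_t)$. The formula for $\Psi$ applies to each of these families and
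gives the required isotopy.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{section:proof}

\subsection{The choice of $g$}
We identify the one-point compactification of $\Int\Delta\times\{|p|<1\}$
with $S^{d+c}$, so that $g$ represents an element of $\pi_{d+c}(Y)$. Let
$D_0\subset Y$ be the cocore of the $b$-handle. We represent $s$ and $t$ by maps
of $D^{a+1}$ and $D^b$ that equal $0$ near the boundary, and whose images lie in
the union of $D^m$ with the respective handle. We may assume that $t$ meets
$D_0$ exactly once, transversely and at the centre of~$D^b$.
There are two cases.

\begin{itemize}
\item[(I)] The first pair of handles is omitted, $c=0$, $b=d$, and $g=t$.
\item[(II)] We have $a+b=d+c$, and $g$ is the Whitehead product $[s,t]$.
Explicitly, write
\[ S^{d+c}=(D^{a+1}\times\partial D^b)\cup(\partial D^{a+1}\times D^b),\]
with the point at infinity on the corner. Then $g$ is given by $s$ on the first
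piece and by $t$ on the second.
\end{itemize}

In both cases $g$ is null-homotopic in~$Y_t$. In case (II) it is also
null-homotopic in~$Y_s$.

\subsection{The variation of the monodromy}
Let $D:=D_0\times\Delta\subset V$ be the cocore of the $b$-handle of~$V$, and
set
\[ \widehat{D}:=D\times\{0\}\times\{|p|\leq 2\}\subset A.\]
This is a properly embedded disc of dimension $m+d-b+c$, which equals $m$ in
case (I) and $m+a$ in case~(II).

\begin{prop}
\label{prop:variation}
The variation $\var(\Psi,\widehat{D})$ is essential in~$A$. In case~(I), its
image in $\pi_m(A_t)\cong\pi_m(K)$ equals $\pm\theta$.
\end{prop}

\begin{proof}
We identify $K/\Delta$ with $K$ up to homotopy. Set $Z:=K$ in case~(I) and
$Z:=K\vee S^{a+1}$ in case~(II). Define $\kappa\co V\rightarrow Z$ as
follows. On $U$ it is the projection to $K/\Delta$. On $Y\times\Delta$ it is
constant in case~(I). In case (II) it is the projection to~$Y$, followed by a
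map $\kappa_0\co Y\rightarrow S^{a+1}$ that collapses $D^m$ and the
$b$-handle and has degree one on~$s$. Then $\kappa(D)$ is the base point~$*$.
Since $\kappa_0\circ g$ is null-homotopic, in either case each map
$\kappa\circ f_p$ is homotopic to the inclusion $K\subset Z$. We also write
$\kappa$ for its composite with the projection of $A$, or of $V\times\R^c$,
to~$V$.

\emph{Step 1: reduction to a family of fibres.}
Let $N\subset U$ be a small disc bundle over $K$ that contains the support
of~$\tau$. The map $E(x,p):=(e_p(x),p)$ embeds $N\times\R^c$ into $V\times\R^c$.
Let $\Theta$ be the diffeomorphism of $V\times\R^c$ obtained by conjugating
$\tau\times\id$ with~$E$ and extending by the identity, so that
$\Theta(x,p)=(\tau_p(x),p)$. The support of $\tau$ is disjoint from~$D$, and
$\kappa$ is constant on~$D$. Therefore $\kappa\circ\var(\Psi,\widehat{D})$ is
represented, up to sign, by
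\[ \kappa\circ\Theta\co\bigl(D\times\{|p|\leq 2\},\partial\bigr)
\longrightarrow(Z,*).\]
This class does not change under isotopies of the embedding $E$ that are fixed
for $|p|\geq 1$. Such isotopies need not preserve the coordinate~$p$.

By Lemma~\ref{lem:h-principle}~(i) we may thus take $E$ to be a tubular
neighbourhood of the embedding
\[ f\co K\times\R^c\longrightarrow V\times\R^c,\qquad f(u,p):=(f_p(u),p).\]
This embedding is transverse to $D\times\R^c$, with preimage
$F:=g^{-1}(D_0)\subset\Delta\times\R^c$. We may arrange that the tubular
neighbourhood meets $D\times\R^c$ precisely in the fibres over~$F$. By
crushing the fibres, we can deform $\kappa$, through maps that send
$D\times\R^c$ to~$*$, until
$\kappa\circ E=\kappa\circ f\circ(\pi\times\id)$.

Trivialise the disc bundle $N\times\R^c$ over $\Delta\times\R^c$, and consider
\[ \Gamma:=\kappa\circ f\circ\bigl((\pi\circ\tau)\times\id\bigr)\co
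(\Delta\times\R^c)\times D^m\longrightarrow Z.\]
We have shown that $\pm\kappa\circ\var(\Psi,\widehat{D})$ is the composite
\begin{equation}
\label{eqn:composite}
S^{\dim\widehat{D}}\longrightarrow (F\times D^m)/(F\times\partial D^m)
\stackrel{\Gamma}{\longrightarrow}Z,
\end{equation}
where the first map is the collapse onto a tubular neighbourhood.
The map $\Gamma$ has two properties:
\begin{itemize}
\item[($\Gamma$1)] For $z\in F$, the restriction of $\Gamma$ to
$\{z\}\times D^m$ sends the boundary to~$*$, and it is freely homotopic
to~$\pm\theta$ as a map of~$S^m$. This follows from the definition of~$\theta$,
since $\kappa\circ f_p$ is homotopic to the inclusion of~$K$.
\item[($\Gamma$2)] For all $z\in\Delta\times\R^c$ we have
$\Gamma(\{z\}\times\partial D^m)=\{\kappa(f(z))\}$, since $\tau$ is the
identity near~$\partial N$.
\end{itemize}

\emph{Step 2: case (I).}
Here $F$ is a point, so (\ref{eqn:composite}) equals $\pm\theta$, which is
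non-zero by Lemma~\ref{lem:Whitehead}. The map $\kappa$ extends to a homotopy
equivalence $A_t=V_t\rightarrow K$. This proves the proposition in case~(I).

\emph{Step 3: case (II).}
Here $F=\partial D^{a+1}\times\{0\}$ is an $a$-sphere. It bounds the disc
\[ B:=\bigl(\partial D^{a+1}\times[0,w]\bigr)\cup
\bigl(D^{a+1}\times\{w\}\bigr),\]
where $w\in\partial D^b$ is chosen such that $B$ avoids the point at
infinity, and $[0,w]$ is a radius of~$D^b$. The map
$\kappa\circ f\co(B,F)\rightarrow(Z,*)$ represents the class $\iota_{a+1}$ of
the wedge summand~$S^{a+1}$, up to sign.

Suppose first that $a=0$. Then $F$ consists of two points, and $B$ is an arc
that maps to the generator $\iota_1$ of $\pi_1(K\vee S^1)$. By ($\Gamma$1),
one of the two points contributes a $\pi_1$-translate $\theta'$ of $\pm\theta$
to (\ref{eqn:composite}). By ($\Gamma$2), applied along~$B$, the other
contributes $\pm\iota_1^{\pm1}\cdot\theta'$. These two classes lie in different
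copies of $K$ in the universal cover of~$Z$. Since $\theta\neq 0$, their sum
is non-zero.

Now suppose that $a\geq 1$, so that $Z$ is simply connected. We have
\[ (F\times D^m)/(F\times\partial D^m)\simeq S^m\vee S^{m+a}.\]
By ($\Gamma$1), the family $\Gamma|_{F\times D^m}$ is obtained, up to
homotopy, from the constant family $\pm\theta$ by adding a class
$\beta\in\pi_{m+a}(Z)$ on the top cell. Consider the restriction of
$\Gamma$ to the sphere
\[ \partial(B\times D^m)=(B\times\partial D^m)\cup(F\times D^m).\]
On the first piece it is $\pm\iota_{a+1}$, by ($\Gamma$2). If the family on the
second piece were constant, this restriction would be the Whitehead product
$\pm[\iota_{a+1},\theta]$. So it represents
$\pm[\iota_{a+1},\theta]\pm\beta$. On the other hand, it extends over
$B\times D^m$. Hence
\[ \beta=\pm[\iota_{a+1},\theta].\]

The collapse map in (\ref{eqn:composite}) has degree $\pm1$ on the top cell,
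and we have
$\pi_{m+a}(S^m\vee S^{m+a})=\pi_{m+a}(S^m)\oplus\Z$. So
(\ref{eqn:composite}) represents
\[ \theta\circ\zeta\pm[\iota_{a+1},\theta]\]
for some $\zeta\in\pi_{m+a}(S^m)$. Suppose this class were zero. Projecting
$Z$ onto~$K$ would give $\theta\circ\zeta=0$, and hence
$[\iota_{a+1},\theta]=0$. This contradicts Lemma~\ref{lem:Whitehead}.
\end{proof}

\subsection{Conclusion of the proof}
Given $n\geq 7$, write $n=4r-1+c$ with $r\geq 2$ and $c\in\{0,1,2,3\}$. Then
$\dim A=2n-2$ and $d+1=n-c-2$. We choose the remaining data, including a
Weinstein domain $A'\supset A$, as follows.

\begin{itemize}
\item If $c\geq 1$, take case (II) with $a=c$ and $b=d$, and set $A':=A_t$.
\item If $c=0$ and $2\leq k\leq n-3$, take case (II) with $a=k-2$ and
$b=d-a$, and set $A':=A_s$.
\item If $c=0$ and $k=n-2$, take case (I), and set $A':=A_t$.
\end{itemize}

These values of $a$ and $b$ satisfy the inequalities in
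Section~\ref{subsection:pages}. Define
\[ (M,\xi):=\Open(A,\Psi),\qquad (M',\xi'):=\Open(A',\Psi).\]

(a) The group $\pi_1(A)$ is $\Z$ if $k=2$, and $\Z^c$ otherwise. The domain
$A_t$ is obtained from $A$ by attaching handles of index at least
$b+1\geq 3$, and $\Psi$ is isotopic to the identity in $\Symp^c(A_t)$ by
Proposition~\ref{prop:trivial}. So Proposition~\ref{prop:page} applies to
$A$ and~$\Psi$. By Proposition~\ref{prop:variation} and
Corollary~\ref{cor:obstruction}, the contact manifold $(M,\xi)$ has no
symplectically aspherical filling.

(b) By Proposition~\ref{prop:trivial}, $\Psi$ is isotopic to the identity
in $\Symp^c(A')$. Hence $(M',\xi')$ is contactomorphic to
$\partial(A'\times D^2)$ by (O1) and (O2).

(c) By (O3), $(M',\xi')$ is obtained from $(M,\xi)$ by subcritical surgeries,
one for each handle of $A'$ not contained in~$A$. For $c=0$ there is one
such handle, and its index is~$k$.
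\qed

\section{The belt sphere}
\label{section:belt}
For $n=4r-1$ and $k=n-2$ we use the example from case~(I). Here $A'=A_t$ is
deformation equivalent to~$U$, so $M'$ is the simply connected manifold
$\partial(U\times D^2)$. The belt sphere of the surgery has dimension
$2n-1-k=m$.

\begin{proof}[Proof of Theorem~\ref{thm:belt}]
Let $T$ be the trace of the surgery, a cobordism from $M$ to~$M'$. Up to
homotopy, $T$ is obtained from $M'$ by attaching an $(m+1)$-cell along the
belt sphere. The class $\sigma\in\pi_m(M')$ of the belt sphere therefore
generates the kernel of $\pi_m(M')\rightarrow\pi_m(T)$.

The two inclusions $A\subset M\subset T$ and $A\subset A'\subset M'\subset T$
are homotopic, and $\var(\Psi,\widehat{D})$ is null-homotopic in~$M$. So the
image of this variation in $\pi_m(M')$ is an integer multiple of~$\sigma$.
By Proposition~\ref{prop:variation}, it is also the image of the non-zero class
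$\pm\theta\in\pi_m(A')$.

Now let $W'$ be any symplectically aspherical filling of $(M',\xi')$. By
Proposition~\ref{prop:page}, applied to $A'$ with no handles attached, the
inclusion $A'\rightarrow W'$ is a homotopy equivalence. So a multiple of
$\sigma$ is non-zero in $\pi_m(W')$, and hence so is~$\sigma$.
\end{proof}

\begin{rem}
By \cite{bgz19}, every symplectically aspherical filling of this
$(M',\xi')$ is diffeomorphic to $U\times D^2$. Theorem~\ref{thm:belt}
shows that in none of them does the belt sphere bound a disc. In the lowest
dimension, $M'$ is a $13$-manifold whose subcritical filling is homotopy
equivalent to~$S^4$, and the belt sphere represents a non-zero
element of~$\pi_8(S^4)$.
\end{rem}

\end{document}
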